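\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\qed}{\hspace*{\fill}$\Box$\medskip}
\newcommand{\pf}{\noindent{\bf Proof.} }
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\e{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{Lemma}{Lemma}

\begin{document}

\title{The optimal exponents of discrete harmonic measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bolthausen and M\"unch-Berndl proved that the entrance distribution of simple
random walk into a subset of $\{1,\dots,n\}^d$ gives mass $n^{-\beta}$ or more
to at most $n^\rho$ points, for some $\rho<d$. We identify the best exponent.
For all $d\ge2$ and $\beta>d-1$ it is the universal dimension spectrum
$F_d(\beta)$ of harmonic measure in $\R^d$, which we show to be concave and to
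be approximated by self-similar Cantor sets. The best exponent for the number
of points carrying most of the mass is the maximal dimension of harmonic
measure in $\R^d$. We also give a direct proof of the conjecture of Binder,
Makarov and Smirnov that, for $\beta>1$, the spectrum of arbitrary plane
domains equals that of simply connected ones. Thus the exponent in $\Z^2$ is
determined by the integral means of conformal maps.
\end{abstract}

\section{Introduction}

Let $(S_k)$ be simple random walk in $\Z^d$, $d\ge2$, and let $\tau_A$ be the
first time $k\ge0$ at which it lies in a nonempty set $A$. The discrete
harmonic measure of $A$ seen from $x$ is
$$
\nu_{A,x}(y)=\P^x(\tau_A<\infty,\ S_{\tau_A}=y).
$$
Write $Q^d(n)=\{1,\dots,n\}^d$ and
$$
N_d(n,\beta)=\max_{A\subset Q^d(n),\ x\in\Z^d}
\bigl|\{y:\nu_{A,x}(y)\ge n^{-\beta}\}\bigr| .
$$

We compare this with the harmonic measure $\omega$ of a bounded domain
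$\Omega\subset\R^d$. Let $\dim$ denote Hausdorff dimension, and let
$\dim\omega$ be the least dimension of a Borel set carrying $\omega$. Put
$$
E_\beta(\Omega)=\Bigl\{y\in\partial\Omega:\ \limsup_{r\to0}
\frac{\log\omega(B(y,r))}{\log r}\le\beta\Bigr\},
$$
$$
F_d(\beta)=\sup_\Omega\,\dim E_\beta(\Omega),\qquad
D_d=\sup_\Omega\,\dim\omega .
$$
For $d=2$, let $F^{sc}(\beta)$ be the first supremum restricted to simply
connected domains.

\medskip
\noindent{\bf Theorem.}
{\it (A) For all $d\ge2$ and $\beta>d-1$,
$$
\lim_{n\to\infty}\frac{\log N_d(n,\beta)}{\log n}=F_d(\beta).
$$
On this range $F_d$ is concave, and it does not change if $\Omega$ is required
to be a ball minus a self-similar Cantor set.

(B) If $\beta>D_d$, then $F_d(\beta)<\beta$, and there is $c>0$ such that for
all large $n$, all $A\subset Q^d(n)$ and all $x$,
$$
\nu_{A,x}\bigl(\{y:\nu_{A,x}(y)\le n^{-\beta}\}\bigr)\le n^{-c}.
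$$
In particular, at most $n^\beta$ points carry all but $n^{-c}$ of the mass.
If $\beta<D_d$, there are $\e>0$, $n_k\to\infty$, $A_k\subset Q^d(n_k)$ and
$x_k$ such that
$$
\nu_{A_k,x_k}(A_k\setminus\tilde A)\ge\e\quad\text{whenever }
|\tilde A|\le n_k^\beta .
$$
Moreover $F_d(\beta)=\beta$ for $d-1<\beta\le D_d$.

(C) The limit in (A) does not change if $A$ is required to be connected. For
$\beta>1$ we have $F_2(\beta)=F^{sc}(\beta)$.}

\medskip
\noindent{\bf Remarks.} (1) Benjamini \cite{Be} showed that most of the mass
of $\nu_{A,x}$ lies on $o(n^d)$ points. Bolthausen and M\"unch-Berndl
\cite{BM} adapted Bourgain's proof of $D_d<d$ \cite{Bo} to show that the upper
limit in (A) is less than $d$. Following Jones and Makarov \cite{JM}, they
also showed that it tends to $d$ as $\beta\to\infty$. They deduced that
$n^{\rho(d)}$ points carry most of the mass, for an unspecified $\rho(d)<d$.
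By (B), the infimum of the admissible $\rho(d)$ is $D_d$. For connected sets
in $\Z^2$, see Lawler \cite{La93}.

(2) Jones and Wolff \cite{JW} proved $D_2=1$. Wolff's snowflakes
\cite{Wo,LVV} give $D_d>d-1$ for $d\ge3$. Recently Colbrook and Sadeghi
\cite{CS} and Badger and Jain \cite{BJ} proved $D_d<d-1+e^{-2}$, and
\cite{CS} also contains $D_3<102/49$. By (B), in $\Z^3$ all but a negative
power of $n$ of the mass always lies on $n^{102/49}$ points, while
$n^{2+\delta}$ points are not enough if $\delta$ is small. The theorem does not
give numerical values: those of $F_d$, and of $D_d$ for $d\ge3$, remain unknown.

(3) The equality $F_2=F^{sc}$ is the conjecture of Binder, Makarov and Smirnov
\cite{BMS}, who proved its analogue for polynomial Julia sets. Binder and Jones
announced in 2002 a reduction of the general case to Julia sets (see
\cite{BD}), but I know of no published proof. The argument below uses no
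polynomial dynamics. Together with Makarov's formula for $F^{sc}$ \cite{Ma},parts (A) and (C) give
$$
\lim_{n\to\infty}\frac{\log N_2(n,\beta)}{\log n}
=\inf_{0\le t\le2}\bigl[\,t+\beta\,({\cal B}(t)+1-t)\,\bigr],\qquad\beta>1,
$$
where $\cal B$ is the universal integral means spectrum of bounded univalent
functions.

(4) The theorem also holds for the harmonic measure from infinity,
$\bar\nu_A(y)=\lim_{|x|\to\infty}\P^x(S_{\tau_A}=y\mid\tau_A<\infty)$. This is
proved in Section \ref{s:inf}.

(5) Approximation by self-similar sets goes back, in the plane, to Carleson
and Jones \cite{CJ} and Makarov \cite{Ma}. The replacement of boundary pieces
by balls goes back to \cite{JW}. For the single number $D_d$, a reduction to
self-similar sets is given in \cite{CS}, and a description by blow-ups of
subharmonic functions in \cite{BJ}. Our selection of good scales is a form of
Pliss's lemma. The deformation in Section \ref{s:def} is the wringing of
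Branner and Hubbard \cite{BH}, applied here to a union of discs. Combining such
a deformation with the maximum principle is the idea of \cite{BMS}; Eremenko
and Hayman \cite{EH} used a similar argument for lemniscates.

\section{Proof}

Throughout, $B$ is the open unit ball, and $\lambda Q$ is the concentric dilate
of a ball or cube $Q$. The positive constants $c,C$ may change from line to
line. We use classical potential theory as in \cite{AG}, the Harnack inequality
and Green's function bounds for random walk as in \cite{La}, and distortion
theorems as in \cite{Po}. The Riesz measure of a subharmonic function $u$ is
$\Delta u$. If $u\ge0$ and $Q$ is a ball or cube of size $\ell$, then
integration by parts against a cutoff function gives
\begin{equation}\label{mass}
\Delta u(Q)\le C\ell^{d-2}\sup_{2Q}u .
\end{equation}
The same holds on $\Z^d$, where $\Delta g(y)=\E^yg(S_1)-g(y)$.

\subsection{Patterns}

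All the exponents will be compared with one that is defined by finite
configurations. Let $x_0=-2e_1$, and let $T$ be the closed ball of radius $1/2$
about $x_0$. A {\it pattern} of ratio $r$ consists of a compact set $K$ and
similarities $\phi_1,\dots,\phi_J$ of ratio $r$ such that the balls
$\phi_j(4\bar B)$ are disjoint and contained in $B$. There are two kinds.
\begin{itemize}
\item In a {\it free} pattern, $K=\bigcup_j\phi_j(L)$ with $L=\bar B$.
\item In a {\it connected} pattern, $L=\bar B\cup[e_1,4e_1]$, the set $K$ is
connected, $[e_1,4e_1]\subset K\subset L$, and
$K\cap\phi_j(4\bar B)=\phi_j(L)$ for all $j$.
\end{itemize}
The {\it weight} $p_j$ is the minimum over $x\in T$ of the probability that
Brownian motion from $x$ hits $\phi_j(T)$ before $K\cup\partial(4B)$. The
pattern has {\it type} $(\beta,\rho)$ if $J\ge r^{-\rho}$ and $p_j\ge r^\beta$
for all $j$. We may discard some of the $\phi_j$ (in the free case, together
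with their balls) without decreasing the other weights.

\begin{Lemma}\label{reverse}
If Brownian motion from $\phi_j(x_0)$ hits $T$ before $K\cup\partial(4B)$ with
probability $q$, then $p_j\ge c(d)\,r^{d-2}q$.
\end{Lemma}

\pf Let $g$ be the Green's function of $4B\setminus K$. Since
$g(\cdot,x_0)\ge c$ on $T$, we have $g(\phi_j(x_0),x_0)\ge cq$. Symmetry and
Harnack's inequality give $g(\cdot,\phi_j(x_0))\ge cq$ on $T$. On
$\partial\phi_j(T)$ this function is at most $Cr^{2-d}$, by comparison with the
exterior of $\phi_j(\bar B)$. Apply the maximum principle. \qed

Two patterns of the same kind can be composed: replace each $\phi_j(L)$ in $K$
by $\phi_j(K')$, and use the maps $\phi_j\circ\phi_i'$. Connectedness is
preserved, because $\phi_j(L)$ is attached to the rest of $K$ only at
$\phi_j(4e_1)$. The ratios multiply, and by the strong Markov property the new
weights are at least $p_jp_i'$. Composing iterates of two patterns, we see that
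the closure of the set of types is convex. Let $R(\beta)$ be the largest $\rho$
such that $(\beta,\rho)$ lies in this closure for free patterns. Define
$R^c(\beta)$ in the same way for connected patterns. Both functions are concave
and nondecreasing.

From $\phi_j(T)$, Brownian motion hits $\phi_j(L)$ before leaving $\phi_j(4B)$
with probability at least $c$. Hence $\sum p_j\le C$. Applied to iterates, this
gives $R(\beta)\le\beta$ and $R^c(\beta)\le\beta$.

Equality holds at $\beta=d-1$. Take $\phi_j(x)=rx+z_j$, where $z_j$ runs through
$(\{0\}\times9r\Z^{d-1})\cap\frac12B$. In the connected case, join the sets
$\phi_j(L)$ by adding $\bar B\cap\{x_1\ge4r\}$ and $[e_1,4e_1]$. The half-space
$\{x_1<-r\}$ misses $K$, so $q\ge cr$ in Lemma \ref{reverse}. Thus
$p_j\ge cr^{d-1}$, while $J\ge cr^{1-d}$.

It follows that on $(d-1,\infty)$ both functions are continuous, with slopes in
$[0,1]$. Put $\Pi(t)=\sup(\rho-t\beta)$, the supremum being over all types of
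free patterns. Then $\Pi(t)\ge(1-t)(d-1)$, and
\begin{equation}\label{legendre}
R(\beta)=\inf_{0<t\le1}\bigl(\Pi(t)+t\beta\bigr),\qquad\beta>d-1 .
\end{equation}
For $0<t\le1$, every free pattern satisfies
\begin{equation}\label{moment}
\sum_jp_j^t\le C(d,t)\,r^{-\Pi(t)}\log(1/r).
\end{equation}
Indeed, the weights below $r^{d/t}$ contribute at most $1$. If $J'$ weights lie
in $[p,2p]$, then discarding the others shows that $J'p^t\le r^{-\Pi(t)}$.

\subsection{The lower bounds}

For a compact set $K$, let $A_n(K)$ be the set of vertices of the closed unit
lattice cubes that meet $nK$. It is connected if $K$ is. If $K\subset4\bar B$
and $n\ge3$, a translate of it lies in $Q^d(9n)$.

\begin{Lemma}\label{transfer}
Fix $\alpha,\gamma>0$, and let $n$ be large and $\delta\ge n^{\gamma-1}$. Let
$K\subset4\bar B$ be compact, and let $\phi$ be a similarity of ratio at least
$\delta$ with $\phi(\frac12\bar B)\subset K$. Let $q$ be the probability that
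Brownian motion from $x_0$ hits $\phi(T)$ before leaving $4B$ or coming within
distance $\delta$ of $K$. Then
$$
\nu_{A_n(K),\,nx_0}\bigl(n\phi(3B)\bigr)\ge c(d)\,q-n^{-\alpha}.
$$
\end{Lemma}

\pf By strong approximation \cite[Theorem 7.1.1]{LL}, the walk can be coupled
to a Brownian motion with the same covariance so that they stay within distance
$C\log n$ up to time $n^3$, except with probability $O(n^{-\alpha-1})$. The
probability that the Brownian motion has not left $4nB$ by then is
exponentially small. So with probability at least $q-n^{-\alpha}$ the walk comes
within $C\log n$ of $n\phi(T)$ before hitting $A_n(K)$. From there it enters
$n\phi(\frac12B)$ before leaving $n\phi(3B)$ with probability at least $c$.
\qed

\begin{Lemma}\label{lower}
Let $\beta>d-1$. Then $F_d(\beta)\ge R(\beta)$, even if only balls minus
self-similar Cantor sets are admitted. For $d=2$,
$F^{sc}(\beta)\ge R^c(\beta)$. The lower limit of $\log N_d(n,\beta)/\log n$ is
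at least $R(\beta)$. If only connected sets are admitted, it is at least
$R^c(\beta)$.
\end{Lemma}

\pf By the continuity of $R$ and $R^c$, it is enough to consider one pattern,
of either kind, of type $(\beta',\rho)$ with $\beta'<\beta$ and $\rho>d-2$. Let
$K_k$ be the set of its $k$-th iterate, and write $\phi_w$ for the composition
along a word $w$.

The set $K_\infty=\bigcap K_k$ contains the self-similar Cantor set $\Gamma$ of
the maps $\phi_j$, and equals it in the free case. Since
$\dim\Gamma\ge\rho>d-2$, it is not polar. Let $\Omega$ be the component of
$4B\setminus K_\infty$ containing $T$. For a connected plane pattern, $\Omega$
is simply connected. By self-similarity, Brownian motion from $\phi_w(T)$ hits
$K_\infty$ before leaving $\phi_w(4B)$ with probability at least $c$. So the
harmonic measure from $x_0$ satisfies $\omega(\phi_w(4B))\ge cr^{k\beta'}$ for
words of length $k$. Therefore $\Gamma\subset E_\beta(\Omega)$.

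For the lattice, fix a small $\gamma>0$. Passing to an iterate, assume that
$r^\gamma\le1/2$. For small $\delta_0>0$, the probabilities defining the weights
lose at most a factor $2$ if the path has to stay at distance more than
$\delta_0$ from $K\cup\partial(4B)$. (This is uniform on $T$ by Dini's
theorem.) Thus Brownian motion reaches $\phi_w(T)$ at distance more than
$\delta_0r^k$ from $K_k$ with probability at least $r^{k(\beta'+\gamma)}$.

Take the largest $k$ with $\delta_0r^k\ge n^{\gamma-1}$, and apply Lemma
\ref{transfer} to $K_k$. There are at least $cn^{(1-\gamma)\rho}$ disjoint balls
$n\phi_w(3B)$. Each contains $O(n^{\gamma d})$ lattice points and has mass at
least $cn^{-\beta'-\gamma}$. If $\beta'+(d+1)\gamma<\beta$ and $n$ is large,
each contains a point of mass at least $n^{-\beta}$. Let $\gamma\to0$. \qed

\subsection{Patterns from subharmonic functions}

\begin{Lemma}\label{extract}
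Let $u$ be subharmonic in $4B$, with $0\le u\le1$. Let $\sigma$ be a probability
measure on $\frac12\bar B$ such that $u=0$ $\sigma$-a.e. Suppose that
$\sigma(B(y,\ell))\le C\ell^s$ for all $y,\ell$, where $s>d-2$. Then there is
$c>0$ with the following property. For arbitrarily small $\ell$, there are
distinct dyadic cubes $Q_1,\dots,Q_J$ of side $\ell$ and positive
$\sigma$-measure, and a free pattern of ratio comparable to $\ell$, such that
$$
\sum_j\sigma(Q_j)\ge c,\qquad p_j\ge c\,\ell^{d-2}\sup_{6Q_j}u .
$$
\end{Lemma}

\pf {\bf (a) Choice of the cubes.} Fix $s_0\in(d-2,s)$. Let $Q^k(y)$ be the
dyadic cube of side $2^{-k}$ containing $y$, and put
$$
X_k=\log_2\sigma(Q^k(y))+s_0k,\qquad Y_k=\max_{i\ge k}X_i,\qquad
P_k=\{y:X_k=Y_k\}.
$$
Then $Y_k\le C-(s-s_0)k$, $\int Y_0\,d\sigma\ge-d$, and
$$
Y_k-Y_{k+1}\le{\bf 1}_{P_k}\log_2\frac{\sigma(Q^k(y))}{\sigma(Q^{k+1}(y))}.
$$
The last logarithm exceeds $\lambda$ on a set of measure at most
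$2^{d-\lambda}$, so it is bounded in $L^2(\sigma)$. Summing over $k<m$ and using
the Cauchy--Schwarz inequality, we get
$\sum_{k<m}\sigma(P_k)^{1/2}\ge cm-C$. Hence $\sigma(P_k)\ge2c_1$ for some
$c_1>0$ and infinitely many $k$.

Take such a $k$, large, and put $\ell=2^{-k}$. The cubes $Q$ of side $\ell$ with
$\sigma(P_k\cap Q)\ge c_1\sigma(Q)>0$ have total measure at least $c_1$. For
each of them, $\sigma_Q=\sigma|_{P_k\cap Q}/\sigma(Q)$ has mass at least $c_1$.
It gives mass at most $(\ell'/\ell)^{s_0}$ to every dyadic cube of side
$\ell'\le\ell$. Keep a subfamily $Q_j$, with centres $z_j$ and total measure at
least $c$, such that the balls $U_j=B(z_j,12\sqrt d\,\ell)$ have disjoint
closures.

{\bf (b) Replacement by balls.} Fix $j$ and drop it from the notation. Let $h$
be the Poisson integral of $u$ in $U$, let $g$ be the Green's function of $U$,
and put $m=h(z)$. By Harnack's inequality $h\asymp m$ on $\frac12\bar U$, so
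$m\ge c\sup_{6Q}u$. Since $s_0>d-2$, the potential
$V=\int g(\cdot,y)\,d\sigma_Q(y)$ is at most $C\ell^{2-d}$. Also
$V\ge c\,g(\cdot,z)$ outside $\frac14U$.

The function $h-u$ is nonnegative and superharmonic, and it is at least $cm$
$\sigma_Q$-a.e. The domination principle gives $h-u\ge cm\ell^{d-2}V$ in $U$.
So for small constants $c_2,c_3$, the function
$v=h-c_2m\ell^{d-2}g(\cdot,z)$ satisfies
$$
v\ge u\ \text{ on }U\setminus\tfrac14U,\qquad
v\ge cm\ \text{ on }\partial(\tfrac12U),\qquad
v\le0\ \text{ on }\bar B(z,c_3\ell).
$$
Replace $u$ by $\max(v,0)$ in each $U_j$, and call the result $\tilde u$. Near
$\partial U_j$, it lies between $u$ and the Poisson modification of $u$, and it
agrees with both on $\partial U_j$. Hence $\tilde u$ is subharmonic.

Put $\phi_j(x)=z_j+c_3\ell x$ and $K=\bigcup\phi_j(\bar B)$. Since
$\tilde u\le1$ and $\tilde u=0$ on $K$, the probability of reaching
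$\partial(3B)$ before $K$ is at least $\tilde u$. By Harnack's inequality in
$U_j\setminus K$, this probability is at least $cm_j$ at $\phi_j(x_0)$. From
$\partial(3B)$ one reaches $T$ within $4B\setminus\bar B$ with probability at
least $c$. Lemma \ref{reverse} now gives the claim. \qed

We shall use this lemma locally: restrict $\sigma$ to a small ball of positive
measure, rescale, and normalize $u$ and $\sigma$. In particular it applies to
the Green's function of a bounded domain $\Omega$, extended by zero and
regularized. Away from its pole this function is subharmonic, and its Riesz
measure is a multiple of $\omega$. It vanishes on $\partial\Omega$ outside a
polar set, and a measure $\sigma$ with the above growth does not charge polar
sets.

\subsection{Proof of Theorem (A)}

We first show that $F_d\le R$. Suppose that
$\dim E_\beta(\Omega)>s>d-2$, and let $\e>0$. For some $\ell_0>0$, the compact
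set of points $y\in\partial\Omega$ such that
$\omega(\bar B(y,\ell))\ge\ell^{\beta+\e}$ for all $\ell\le\ell_0$ has dimension
greater than $s$. By Frostman's lemma it carries a measure $\sigma$ to which
Lemma \ref{extract} applies. The resulting patterns have $J\ge c\ell^{-s}$ and,
by (\ref{mass}), $p_j\ge c\,\omega(3\bar Q_j)\ge c\ell^{\beta+\e}$. So
$R(\beta+\e)\ge s$. Together with Lemma \ref{lower}, this proves
\begin{equation}\label{FR}
F_d=R\quad\text{on }(d-1,\infty).
\end{equation}

On the lattice, $A$ may have structure down to the unit scale, where the walk
is not close to Brownian motion. We deal with this by passing to a cube that
maximizes a suitable ratio.

\begin{Lemma}\label{lattice}
Let $0<t\le1$, $q>\Pi(t)$ and $s=q+t(d-2)$. There is $C$ with the following
property. If $Q\subset\Z^d$ is a dyadic cube of side $\ell\ge1$, and $g\ge0$
satisfies $\Delta g\ge0$ on $3Q$, then
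$$
\sum_{y\in Q,\ g(y)=0}(\Delta g(y))^t\le C\ell^s\bigl(\max_{3Q}g\bigr)^t .
$$
\end{Lemma}

\pf Note that $s>d-1-t\ge d-2$. Let $\Theta(g,Q)$ be the left side divided by
$\ell^s(\max_{3Q}g)^t$, with $0/0=0$. Then $\Theta\le\ell^d$. Suppose that
$\Theta(g_k,Q_k)\to\infty$. Replace $Q_k$ by a dyadic subcube on which
$\Theta(g_k,\cdot)$ is largest. Its side $\ell_k$ tends to infinity. Normalize
$\max_{3Q_k}g_k=1$, and let $\sigma_k$ be the probability measure on
$Q_k\cap\{g_k=0\}$ proportional to $(\Delta g_k)^t$. By maximality, every dyadic
subcube $Q'$ of side $\ell'$ satisfies
\begin{equation}\label{frost}
\sigma_k(Q')\le(\ell'/\ell_k)^s\bigl(\max_{3Q'}g_k\bigr)^t
\le(\ell'/\ell_k)^s .
\end{equation}

Fix a small $\delta>0$. For $y$ in the support of $\sigma_k$, let $\tau$ be the
exit time of $B(y,\delta\ell_k)$, and let $G_y$ be the Green's function of this
ball. Harnack's inequality for the harmonic majorant $z\mapsto\E^zg_k(S_\tau)$
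gives
$$
\max_{B(y,\delta\ell_k/2)}g_k\le C\,\E^yg_k(S_\tau)
=C\sum_zG_y(y,z)\,\Delta g_k(z).
$$
In every dimension $d\ge2$ we have $G_y(y,z)\le C\sum m^{2-d}$, the sum being
over dyadic integers $m$ with $|y-z|\le m\le2\delta\ell_k$. By (\ref{frost}),
$$
\sum_y\sigma_k(y)\,G_y(y,z)\le C\ell_k^{2-d}\delta^{s+2-d}.
$$
By (\ref{mass}), the sum of $\Delta g_k$ over $\frac32Q_k$ is at most
$C\ell_k^{d-2}$. Hence
\begin{equation}\label{vanish}
\sum_y\sigma_k(y)\max_{B(y,\delta\ell_k/2)}g_k\le C\delta^{s+2-d}.
\end{equation}

Now rescale $Q_k$ to the unit cube $Q$. Along a subsequence, $\sigma_k$
converges weakly to a probability measure $\sigma$ on $\bar Q$, and the sets
$\{(y,\theta):y\in3Q_k,\ 0\le\theta\le g_k(y)\}$ converge in the Hausdorff
metric. Their limit has the form $\{0\le\theta\le u(y)\}$, with $u$ upper
semicontinuous and $0\le u\le1$.

The function $u$ is subharmonic inside $3Q$. Indeed, suppose that $\varphi$ is
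smooth and $u-\varphi$ has a strict local maximum at $y$. Then $g_k-\varphi$ has
local maxima at lattice points tending to $y$, which forces
$\Delta\varphi(y)\ge0$.

Uniformly in $y\in\bar Q$, we have
$\sup_{B(y,\delta/4)}u\le\max_{B(y,\delta/2)}g_k+o(1)$. The left side is lower
semicontinuous in $y$. So (\ref{vanish}) gives
$\int u\,d\sigma\le C\delta^{s+2-d}$, and $u=0$ $\sigma$-a.e. Finally, cover a
neighbourhood of a small cube $Q'$ of side $\ell$ by boundedly many dyadic cubes
of side at most $\ell$. Then (\ref{frost}) gives
$$
\sigma(Q')\le C\ell^s\bigl(\sup_{6Q'}u\bigr)^t .
$$
Lemma \ref{extract} and (\ref{moment}) now yield, for arbitrarily small $\ell$,
$$
c\le\sum_j\sigma(Q_j)\le C\ell^s\sum_j(\ell^{2-d}p_j)^t
\le C\ell^{\,q-\Pi(t)}\log(1/\ell).
$$
This is a contradiction. \qed

Let $A\subset Q^d(n)$ and $x\notin A$. Let $g(z)$ be the expected number of
visits to $z$ before $\tau_A$, for the walk started at $x$. Then $g=0$ on $A$
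and $\Delta g=\nu_{A,x}-\delta_x$. Consider the maximal dyadic cubes $Q$ of side
$\ell\le n$ that meet $A$ and satisfy $\dist(x,3Q)\ge\ell$. There are $O(1)$ of
each size, and they cover all but $O(1)$ points of $A$.

On $3Q$ we have $g\le C\ell^{2-d}\log n$. For $d\ge3$ this follows from the
bound on the free Green's function. For $d=2$ it follows by killing the walk
only at one point of $A\cap Q$. Lemma \ref{lattice} therefore gives, uniformly
in $A$ and $x$,
\begin{equation}\label{dmoment}
\sum_y\nu_{A,x}(y)^t\le n^{\Pi(t)+o(1)},\qquad0<t\le1 .
\end{equation}
(The case $x\in A$ is trivial.) Thus
$N_d(n,\beta)\le n^{\Pi(t)+t\beta+o(1)}$. With (\ref{legendre}), (\ref{FR}) and
Lemma \ref{lower}, this proves (A). \qed

\subsection{Points of fast decay}

For (B) we need a bound that is uniform over all sets and gains a power of the
scale. Write $M_y(r)=\sup_{\bar B(y,r)}u$, and let $H^{(r)}$ be the
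$r$-neighbourhood of a set $H$. Fix
$$
a>b>D_d+2-d\ \ (\ge1).
$$

\begin{Lemma}\label{compact}
Let $\eta>0$. The following holds for all large integers $\lambda$. Suppose that
$u$ is subharmonic in $4B$ with $0\le u\le1$, and that $P\subset B$ satisfies
$M_y(2^{-i})\le2^{-bi}$ for all $y\in P$ and $0\le i\le\lambda$. Then
$\Delta u(P^{(2^{-\lambda})})\le\eta$.
\end{Lemma}

\pf Otherwise take counterexamples with $\lambda\to\infty$, and pass to limits
in $L^1_{\rm loc}$ and in the Hausdorff metric. We obtain a subharmonic function
$0\le u\le1$ and a compact set $P\subset\bar B$ such that $\mu=\Delta u$
satisfies $\mu(P)\ge\eta$, and $M_y(r)\le Cr^b$ for $y\in P$. So $u=0$ on $P$.
By (\ref{mass}), $\mu|_P$ vanishes on sets of dimension less than $b+d-2$, and
hence on sets of dimension at most $D_d$.

In $3B$ write $u=h-G\mu$, where $h$ is harmonic and $G\mu$ is the Green
potential. There is a positive measure $\mu_0$ on $\partial(2B)$ with
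$G\mu_0=h$ in $2B$. Since $G\mu=G\mu_0$ on $P$, the two measures have the same
balayage onto $P$. The balayage of $\mu$ dominates $\mu|_P$, because $\mu$ does
not charge polar sets. The balayage of $\mu_0$ is a mixture of harmonic measures
of one component of $3B\setminus P$, restricted to $P$. It is therefore carried
by a set of dimension at most $D_d$. This contradicts $\mu(P)>0$. \qed

\begin{Lemma}\label{deviation}
There are $c,C$, depending only on $d$ and $a$, with the following property. If
$u\ge0$ is subharmonic in $\R^d$ and $\mu=\Delta u$ is finite, then for
$0<r<1$,
$$
\mu\{y:M_y(r)\le r^aM_y(4)\}\le Cr^c\,\mu(\R^d).
$$
\end{Lemma}

\pf Let $\eta$ be small, and take a large $\lambda$ from Lemma \ref{compact}.
Let $2^{-k_0}\le r<2^{-k_0+1}$. For $y$ in the support of $\mu$, put
$$
X_k=\log_2M_y(2^{-k})+bk,\qquad Y_k=\max_{k\le i\le k_0+\lambda+4}X_i,\qquad
\delta_k=Y_k-Y_{k+1}\ge0 .
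$$
Since $X_{k+1}\le X_k+b$, on the set to be estimated we have
\begin{equation}\label{drop}
\sum_{-2\le k<k_0}\delta_k\ge(a-b)k_0-C(\lambda).
\end{equation}
For $-2\le k<k_0$ and integers $j\ge0$, let $P_{k,j}=\{\delta_k>j\}$. We claim
that for every set $H$,
\begin{equation}\label{step}
\mu\bigl((H\cap P_{k,j})^{(2^{-k-\lambda-4})}\bigr)
\le C(d)\,\eta\,2^{-j}\,\mu\bigl(H^{(2^{-k+2})}\bigr).
\end{equation}

Put $\ell=2^{-k}$. If $y\in P_{k,j}$, then $X_k>Y_{k+1}+j$, so
\begin{equation}\label{decay}
M_y(2^{-i}\ell)\le2^{-j-bi}M_y(\ell),\qquad1\le i\le\lambda+4 .
\end{equation}
The mean of $u$ on $\partial B(y,2\ell)$ is at least $c(d)M_y(\ell)$. By
(\ref{decay}), for some $i=i(d)$ its mean on $\partial B(y,2^{-i}\ell)$ is at
most half of this. The difference of the two means is at most
$C(d)\ell^{2-d}\mu(B(y,2\ell))$. Therefore
\begin{equation}\label{nondeg}
\ell^{d-2}M_y(\ell)\le C(d)\,\mu(B(y,2\ell)).
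\end{equation}

Cover $\R^d$ by a grid of balls $B'$ of radius $\ell/16$. Suppose that
$P=B'\cap H\cap P_{k,j}$ is nonempty, and let $m=\sup_{y\in P}M_y(\ell)$. By
(\ref{decay}), $u\le2^{-j}m$ on $4B'$, and Lemma \ref{compact} applies in $B'$
to $2^ju/m$. With (\ref{nondeg}), it gives
$$
\mu\bigl(P^{(2^{-k-\lambda-4})}\bigr)\le\eta\,2^{-j}m\,\ell^{d-2}
\le C(d)\,\eta\,2^{-j}\mu(33B').
$$
These balls $33B'$ have bounded overlap and lie in $H^{(4\ell)}$. This proves
(\ref{step}).

Let $\lambda'=\lambda+6$, and let $I$ be a residue class modulo $\lambda'$ in
$[-2,k_0)$. For distinct $k_1,\dots,k_m\in I$, apply (\ref{step}) repeatedly,
starting with the finest scale. This gives
$$
\mu\Bigl(\bigcap_iP_{k_i,j_i}\Bigr)
\le\mu(\R^d)\prod_i\bigl(C(d)\,\eta\,2^{-j_i}\bigr).
$$
Now $2^{\delta_k/2}\le1+\sum_j2^{(j+1)/2}{\bf 1}_{P_{k,j}}$. Expanding the
product, we obtain
$$
\int\prod_{k\in I}2^{\delta_k/2}\,d\mu\le(1+C'(d)\eta)^{|I|}\mu(\R^d).
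$$
At each point where (\ref{drop}) holds, some class $I$ contributes at least the
fraction $1/\lambda'$ of the sum. By Markov's inequality, the measure of these
points is at most
$$
C(\lambda)\bigl[(1+C'(d)\eta)\,2^{-(a-b)/2}\bigr]^{k_0/\lambda'}\mu(\R^d).
$$
Choose $\eta$ so that the bracket is less than $1$. \qed

\subsection{Proof of Theorem (B)}

Let $\beta>\beta_1>D_d$, and take a free pattern of type $(\beta,\rho)$. For
$d\ge3$, let $u$ be the probability that Brownian motion never hits $K$. For
$d=2$, let $u$ be the Green's function with pole at infinity. In both cases
$\mu=\Delta u$ is a dimensional constant times the hitting distribution on $K$
of Brownian motion started uniformly on $\partial(2B)$. Hence
\begin{equation}\label{equil}
\mu(\R^d)\le C,\qquad\mu_j:=\mu(\phi_j(\bar B))\ge c\,p_j\ge c\,r^\beta .
\end{equation}
The mean of $u$ on $\phi_j(\partial(3B))$ is a constant times $r^{2-d}\mu_j$. So
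$M_y(r)\le Cr^{2-d}\mu_j$ for $y\in\phi_j(\bar B)$. Also $M_y(4)\ge c$, since
$K\subset B$.

Apply Lemma \ref{deviation} with $a<\beta_1+2-d$. For small $r$, the balls with
$\mu_j\le r^{\beta_1}$ have total mass at most $Cr^{c_0}$, where $c_0>0$ does
not depend on the pattern. By (\ref{equil}),
$$
J\le Cr^{-\beta_1}+Cr^{c_0-\beta}.
$$
Applied to iterates, this gives $\rho\le\max(\beta_1,\beta-c_0)$. Hence
$F_d(\beta)=R(\beta)<\beta$. By (\ref{legendre}) there is $t\in(0,1]$ with
$\Pi(t)<(1-t)\beta$. Writing $\nu=\nu_{A,x}$ and using (\ref{dmoment}), we get
for large $n$
$$
\sum_{y:\ \nu(y)\le n^{-\beta}}\nu(y)\le n^{-(1-t)\beta}\sum_y\nu(y)^t\le n^{-c}.
$$

For the converse, let $d-2<s<D_d$, and take a domain with $\dim\omega>s$. Then
the lower local dimension of $\omega$ exceeds $s$ on a set of positive measure.
So some nonzero restriction $\sigma$ of $\omega$ satisfies
$\sigma(B(y,\ell))\le C\ell^s$. Lemma \ref{extract} and (\ref{mass}) give free
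patterns with $r\to0$, and numbers $\sigma_j=\sigma(Q_j)$, such that
\begin{equation}\label{spread}
p_j\ge c\,\sigma_j,\qquad\sum_j\sigma_j\ge c,\qquad\sigma_j\le Cr^s .
\end{equation}
Thus $\sum p_j^t\ge cr^{-(1-t)s}$. By (\ref{moment}), letting $s\to D_d$, we get
$\Pi(t)\ge(1-t)D_d$. By (\ref{legendre}), $F_d(\beta)=\beta$ for
$d-1<\beta\le D_d$.

Finally let $\beta<D_d$. Choose $s>\beta$ above, and $\theta>1$ with
$\theta\beta<s$. Put $n=\lceil r^{-\theta}\rceil$. Apply Lemma \ref{transfer} to
the set $\bigcup\phi_j(\frac12\bar B)$, with $\delta=r/4$ and $\alpha=d+1$. The
disjoint balls $n\phi_j(3B)$ have mass at least $c\sigma_j-n^{-d-1}$. A set of
at most $(9n)^\beta$ points meets at most that many of them. By (\ref{spread}),
the remaining balls have total mass at least $c-Cn^\beta r^s-1/n$, which stays
bounded away from zero. \qed

\subsection{A deformation that connects a plane set}\label{s:def}

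In this section $d=2$. For a compact set $K\subset\C$, let $G_K$ be its Green's
function with pole at infinity, $\omega_K$ its harmonic measure from infinity,
and $\capa K$ its logarithmic capacity. Thus
$G_K(z)=\log|z|-\log\capa K+o(1)$ at infinity.

The next lemma makes a union of discs almost connected. It preserves their
harmonic measures and, on average, does not shrink them.

\begin{Lemma}\label{wring}
Let $K$ be a union of $J$ disjoint closed discs with centres $z_j$, and let
$\e>0$. There is a homeomorphism $f$ of $\C$, conformal inside each disc, such
that $K'=f(K)$ has the following properties: $\capa K'=1$,
$\omega_{K'}=f_*\omega_K$, the set $\{G_{K'}\le\e\}$ is a closed Jordan domain
with analytic boundary, and
$$
\prod_j|f'(z_j)|\ge(\capa K)^{-J}.
$$
\end{Lemma}

\pf Let $G=G_K$, and let $G^*$ be its multivalued conjugate. For
$\re\lambda>0$, let $f_\lambda$ be the quasiconformal map fixing $0,1,\infty$
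with Beltrami coefficient
$$
\frac{\lambda-1}{\lambda+1}\,\frac{\overline{\partial G}}{\partial G}
\quad\text{off }K,\qquad0\quad\text{on }K .
$$
By the Ahlfors--Bers theorem \cite{AB}, $f_\lambda(z)$ is jointly continuous and
is holomorphic in $\lambda$. The map $f_1$ is the identity.

Off $K$, the function $\lambda G+iG^*$ solves the same Beltrami equation, so
$(\lambda G+iG^*)\circ f_\lambda^{-1}$ is locally holomorphic. Its real part is
positive, tends to $0$ at $f_\lambda(K)$, and tends to $\infty$ at infinity. Its
imaginary part has period $2\pi$ around infinity. Therefore
$$
G_{f_\lambda(K)}=(\re\lambda)\,G\circ f_\lambda^{-1}.
$$
Along level curves, the conjugate of this function has the same increments as
$G^*\circ f_\lambda^{-1}$. Letting the level tend to zero, we get
$\omega_{f_\lambda(K)}=(f_\lambda)_*\omega_K$.

Fix $\Lambda$ so large that $\Phi=e^{G+iG^*}$ maps $\{G>\Lambda-1\}$ conformally
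onto the exterior of a disc. The exterior conformal map $\Psi_\lambda$ of
$f_\lambda(K)$, defined for $\log|w|>(\Lambda-1)\re\lambda$, then satisfies
$$
\Psi_\lambda(e^{\lambda\Lambda+i\theta})
=f_\lambda\bigl(\Phi^{-1}(e^{\Lambda+i\theta})\bigr).
$$
Its leading coefficient is
$$
a(\lambda)=\frac1{2\pi}\int_0^{2\pi}
f_\lambda\bigl(\Phi^{-1}(e^{\Lambda+i\theta})\bigr)\,
e^{-\lambda\Lambda-i\theta}\,d\theta .
$$
So $a$ is holomorphic, and $|a(\lambda)|=\capa f_\lambda(K)$. It follows that
$$
H(\lambda)=\sum_j\log\bigl|f_\lambda'(z_j)/a(\lambda)\bigr|
$$
is harmonic. It is bounded above, by Koebe's $1/4$-theorem and the monotonicity
of capacity.

We may assume $\e<\Lambda$. Then $H(1)$ is at most the Poisson average of $H$
over the line $\re\lambda=\e/\Lambda$. So some $\lambda$ on this line satisfies
$H(\lambda)\ge H(1)=-J\log\capa K$. Take $f=f_\lambda/a(\lambda)$. Then
$\{G_{K'}\le\e\}=f(\{G\le\Lambda\})$ is bounded by the conformal image of a
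circle. \qed

\begin{Lemma}\label{stalks}
Let $\Gamma$ be a closed Jordan domain with analytic boundary and
$1\le\capa\Gamma\le e$. Let $\ell$ be sufficiently small and $m>0$. Suppose that
$a_1,\dots,a_J\in\Gamma$ are at mutual distances at least $\ell$, and that
$\max_{\bar B(a_j,\ell)}G_\Gamma\ge m$ for all $j$. Put
$k=\lceil\log_2(1/m)\rceil$. Then there is a connected pattern of ratio
comparable to $\ell/k$, with at least $cJ/k$ maps and with all weights at least
$cm/k$. The constants are absolute.
\end{Lemma}

\pf {\bf (a) Choice of points.} Write $G=G_\Gamma$. By Beurling's estimate,
$G\le C\sqrt\ell\le1/100$ on $\bar B(a_j,2\ell)$. So among the maxima of $G$ on
the discs $\bar B(a_j,(1+i/k)\ell)$, $0\le i\le k$, two consecutive ones have
ratio at most $2$. This gives a point $b_j\in\bar B(a_j,2\ell)$ with
$G(b_j)\ge m$ and $G\le2G(b_j)$ on $B(b_j,\ell/k)$. By Beurling's estimate
again,
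$$
c\ell/k\le\dist(b_j,\Gamma)\le2\ell .
$$
Keeping at least $J/k$ indices, assume that $m'\le G(b_j)\le2m'$ for a common
$m'\ge m$.

Let $\psi$ map the half-cylinder $\{\re w>0\}/2\pi i\Z$ conformally onto
$\C\setminus\Gamma$, with $G(\psi(w))=\re w$. Put $w_j=\psi^{-1}(b_j)$. By
Koebe's theorems, $m'|\psi'(w_j)|\asymp\dist(b_j,\Gamma)$, and
$|\im(w_i-w_j)|<3m'$ implies $|b_i-b_j|\le C\ell$. Keeping a fixed fraction of
the indices, we may thus assume that the $\im w_j$ are $3m'$-separated. After a
translation of the cylinder, we may also assume that $|\im w_j|\le\pi/2$.

{\bf (b) The set.} Let $r=c_4\ell/k$ with $c_4$ small, and put
$$
\phi_j(z)=b_j+r(4-z)\,\frac{\psi'(w_j)}{|\psi'(w_j)|},\qquad
r_j=\frac r{|\psi'(w_j)|}\ge\frac{cm'}k .
$$
The disc $\phi_j(4\bar B)$ is tangent at $b_j$ to the level curve of $G$. For
small $c_4$, the distortion theorem gives the following facts.
\begin{itemize}
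\item The preimage of $\phi_j(4\bar B)$ under $\psi$ lies in $B(w_j,m'/2)$.
\item $G>G(b_j)$ on $\phi_j(4\bar B)\setminus\{b_j\}$.
\item $G\le G(b_j)+5.1\,r_j$ on $\phi_j(L)$, and
$G(\phi_j(x_0))\ge G(b_j)+5.9\,r_j$.
\end{itemize}
Add to $\Gamma$ the arcs $\psi([i\im w_j,w_j])$ and the sets $\phi_j(L)$. The
result is connected, lies in $\{G\le3m'\}$, and meets $\phi_j(4\bar B)$ exactly
in $\phi_j(L)$.

Translate so that $0\in\Gamma$, and shrink the whole picture by a small absolute
factor. Add the image under $\psi$ of the ray $\{\im w=\pi\}$, up to its first
point on the unit circle. Rotate this point to $1$, and add $[1,4]$. We now have
a connected pattern.

{\bf (c) The weights.} We follow Brownian motion from $\phi_j(x_0)$ in the
coordinate $w$. The rectangle
$$
\re w_j+5.5\,r_j<\re w<4m',\qquad|\im(w-w_j)|<m'
$$
misses the set. Brownian motion leaves it through the right side with
probability at least $cr_j/m'\ge c/k$.

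Since the shrinking factor is small, on $\{1/2\le|z|\le4\}$ the map $\psi$ is as
close as we wish to $-2e^{w-w_*}$, for some real $w_*\le C$. Hence the rectangle
$$
3m'<\re w<w_*+1/2,\qquad|\im w|<3\pi/4
$$
misses the set and $\partial(4B)$, and $\psi(B(w_*,1/10))\subset T$. From the
exit point of the first rectangle, this small disc is reached within the second
rectangle with probability at least $cm'$. Lemma \ref{reverse} gives
$p_j\ge cm/k$. \qed

\subsection{Proof of Theorem (C)}

By (A) and Lemma \ref{lower}, it suffices to show that $R^c\ge R$ on
$(d-1,\infty)$. For $d\ge3$, add to a free pattern the segments
$\phi_j([e_1,4e_1])$ and $[e_1,4e_1]$, and join them by polygonal arcs outside
the balls $\phi_j(4B)$. Segments are polar, so the weights do not change.

Now let $d=2$. Take a free pattern of type $(\beta,\rho)$ with $\beta>1$ and
$\rho>0$, and consider its iterates, so that $r\to0$. By (\ref{equil}), each
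disc has harmonic measure at least $cr^\beta$. By Harnack's inequality in the
surrounding annulus and comparison with the logarithm, this measure is
comparable to a multiple of arc length on the circle.

Apply Lemma \ref{wring} with $\e=c_5r^\beta$, where $c_5$ is a small absolute
constant. Put $a_j=f(z_j)$ and $\ell_j=r|f'(z_j)|$. By Koebe's theorem, the
discs $B(a_j,\ell_j/4)$ are disjoint and lie in $K'$, so $\ell_j\le4$. Since
$\capa K\le1$, the geometric mean of the $\ell_j$ is at least $r$. Markov's
inequality for $\log(4/\ell_j)$ shows that at least $cJ/\log(1/r)$ of them
exceed $r/e$. Hence there is $\ell\ge r/6$ such that $\ell_j\in[\ell,2\ell]$ for
at least $cJ/\log^2(1/r)$ indices. We keep only these. Comparing areas, we get
$\ell\le r^{\rho/2+o(1)}$.

For normalized univalent functions in the unit disc, the integral of
$|f|^{1/4}$ over the circle is bounded by an absolute constant (Prawitz's
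theorem). So $f$ maps at least half of the $j$-th circle into $B(a_j,C\ell)$.
Since $f$ preserves harmonic measure,
$$
\omega_{K'}(B(a_j,C\ell))\ge cr^\beta .
$$
Here $c$ and $C$ do not depend on $c_5$. As $G_{K'}(a_j)=0$, Jensen's formula
gives $\max_{\bar B(a_j,2C\ell)}G_{K'}\ge2\e$ if $c_5$ is small.

The set $\Gamma=\{G_{K'}\le\e\}$ has capacity $e^\e$ and Green's function
$(G_{K'}-\e)^+$. After keeping a fixed fraction of the $a_j$, we can apply Lemma
\ref{stalks} at the scale $2C\ell$, with $m=\e$. Along a subsequence,
$\ell=r^{\theta+o(1)}$ for some $\theta\in(0,1]$. We obtain connected patterns
of ratio $r^{\theta+o(1)}$, with at least $r^{-\rho+o(1)}$ maps and with weights
at least $r^{\beta+o(1)}$. Thus
$$
R^c(\beta/\theta)\ge\rho/\theta .
$$
The function $x-R^c(x)$ is convex and vanishes at $x=1$. Since $\rho\le\beta$,
it follows that
$$
\beta-R^c(\beta)\le\frac{\beta-1}{\beta/\theta-1}\cdot\frac{\beta-\rho}\theta
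\le\beta-\rho .
$$
Hence $R^c(\beta)\ge\rho$, and $R^c\ge R$ by continuity. \qed

\subsection{Harmonic measure from infinity}\label{s:inf}

We prove Remark (4). Consider the sets $A=A_n(K)$ used in the lower bounds. A
walk from far away that enters $5nB$ reaches $nT$ before $A$ with conditional
probability at least $c$. By Harnack's inequality,
$\bar\nu_A\ge c\,\nu_{A,nx_0}$. So the lower bounds carry over.

For the upper bounds it suffices to prove (\ref{dmoment}) for $\bar\nu_A$. For
$d=2$, let $|x|\to\infty$. For $d\ge3$, put $g(z)=\P^z(\tau_A=\infty)$ and
$\mu=\Delta g$. Then $\bar\nu_A=\mu/\kappa$, where
$\kappa=\mu(A)\le Cn^{d-2}$ is the capacity of $A$.

The potential of $\mu$ equals $1$ on $A$. So every point of $A$ lies in a dyadic
cube $Q$, of side $\ell\le2n$, with $\mu(3Q)\ge c\ell^{d-2}/\log n$. There are
at most $C\kappa\ell^{2-d}\log n$ such cubes of side $\ell$. In particular
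$\ell^{d-2}\le C\kappa\log n$. Sum Lemma \ref{lattice} over these cubes, using
$g\le1$ and $s>d-2$. For every $q>\Pi(t)$ we get
$$
\sum_y\bar\nu_A(y)^t\le C\kappa^{-t}(\kappa\log n)^{s/(d-2)}\le n^{q+o(1)}.
$$
This is the required bound. \qed

\end{document}
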